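\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{nota}{Notation}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bH}{\mathbf{H}}

\begin{document}
\title[Stable isomorphisms requiring many variables]{Stably isomorphic contractible affine varieties requiring arbitrarily many extra variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of variables needed to make two stably isomorphic contractible smooth complex affine varieties isomorphic is unbounded. For every $n$, we construct algebraic families of such varieties whose $\A^n$-cylinders have arbitrarily many moduli and whose $\A^{n+2}$-cylinders are all isomorphic. We obtain the same result for the stable equivalence of smooth hypersurfaces in affine spaces.
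\end{abstract}
\maketitle

\section*{Introduction}

Two affine varieties $X$ and $Y$ are called stably isomorphic if $X\times\A^m\cong Y\times\A^m$ for some $m\geq 0$. The generalized Cancellation Problem asks whether one can always take $m=0$, and the answer is known to be negative since the examples of Hochster \cite{Ho} and Danielewski \cite{Da}, see \cite[\S 3.3]{AO} for a survey. This leaves the quantitative form of the problem: how large can the least such $m$ be? The question is of particular interest for contractible varieties, the class in which affine spaces have to be recognized and in which the topology of $X$ and $Y$ gives no information.

\smallskip

The failure of cancellation among contractible smooth complex affine threefolds was discovered by Dubouloz, Moser-Jauslin and Poloni \cite{DMP}, and their families were extended to all higher dimensions by Dubouloz and Ghosh \cite{DG}. Cancellation has recently been disproved for the complex affine spaces themselves, in dimension four in \cite{OAI} and then in every dimension at least four, see Asok, Dubouloz, Wendt and Wittich \cite{ADWW}. In all these examples, one extra variable suffices. Families for which exactly two are needed were found by Dubouloz \cite{Du} among affine cubic surfaces, but these surfaces are not contractible. Further examples come from total spaces of stably trivial vector bundles over non-uniruled bases, as in the work of Jelonek \cite{Je}. By Raynaud \cite{Ra}, a stably trivial bundle may need many trivial summands to become trivial, but the obstruction lies in the cohomology of the base, hence in that of the total space.

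The situation is similar for the Stable Equivalence Problem of Makar-Limanov, van Rossum, Shpilrain and Yu \cite{MRSY}. Two hypersurfaces of $\A^N$ are called equivalent if an automorphism of $\A^N$ maps one onto the other, and stably equivalent if their $\A^m$-cylinders are equivalent in $\A^{N+m}$ for some $m$. Poloni \cite{Po} showed that the two notions differ for every $N\geq 3$, again with $m=1$.

\smallskip

In this article, we prove that in both problems no fixed number of extra variables is sufficient.

\medskip

\noindent{\bf Theorem.}
Let $n\geq 0$ and $k\geq 1$ be integers and let $T=\Gm^k$. Over the field of complex numbers, the following hold:
\begin{itemize}
\item[1.] There exists a smooth affine morphism $\mathcal{X}\to T$ whose closed fibers $X_\lambda$ are contractible varieties of dimension $3n+6$, all biholomorphic to each other. For every $\lambda$, there are only finitely many $\mu$ such that $X_\lambda\times\A^n\cong X_\mu\times\A^n$, whereas the varieties $X_\lambda\times\A^{n+2}$ are all isomorphic.
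\item[2.] There exists an algebraic family of smooth irreducible hypersurfaces $H_\lambda\subset\A^{3n+6}$, $\lambda\in T$, all equivalent under holomorphic automorphisms. For every $\lambda$, there are only finitely many $\mu$ such that $H_\lambda\times\A^n$ and $H_\mu\times\A^n$ are equivalent, whereas the hypersurfaces $H_\lambda\times\A^{n+2}$ are all equivalent.
\end{itemize}

\medskip

We do not determine the isomorphism types of the intermediate $\A^{n+1}$-cylinders. It follows nevertheless that every positive integer occurs as the exact number of variables required.

\medskip

\noindent{\bf Corollary.}
For every $n\geq0$, there exist uncountably many contractible smooth complex affine varieties with pairwise non-isomorphic $\A^n$-cylinders and with isomorphic $\A^{n+1}$-cylinders. The same holds for smooth hypersurfaces of an affine space up to equivalence.

\medskip

Indeed, group the parameters $\lambda$ according to the isomorphism class of $X_\lambda\times\A^{n+1}$. If one group is uncountable, then the theorem provides the required varieties inside this group. Otherwise there are uncountably many groups, and we take one variety $X_\lambda\times\A^1$ from each. The argument for hypersurfaces is identical.

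The theorem also shows that a bound in terms of the dimension, if one exists, must grow at least linearly. We do not settle whether such a bound exists. Nor do we settle the case where one of the two varieties is an affine space: the varieties $X_\lambda$ dominate a variety of log-general type, and our proof depends on this.

\medskip

The article has two sections. In the first, we introduce varieties of Koras--Russell type twisted by an invertible matrix on a hypersurface $Z$ of a contractible base, and we show that they are contractible and stably isomorphic. The stable isomorphisms are obtained by enlarging the matrix until it lifts to the base, a device taken from \cite{DMP} and \cite{DG}. In the second, we show that an isomorphism which uses too few variables preserves a Chern class of the matrix in the Deligne--Beilinson cohomology of $Z$. This combines Raynaud's use of the cohomology of $\GL_N$ with the idea, found in Kaliman's work on extensions of isomorphisms \cite{Ka}, of testing differentials at singular points.

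\section{Stable isomorphism types and contractibility}

All varieties are defined over $\C$, and topological notions refer to the Euclidean topology.

\begin{nota}\label{nota}
We fix an integer $r\geq 2$ and pairwise coprime integers $2\leq a_1<\cdots<a_r$. For a row vector $z=(z_1,\ldots,z_r)$, we put $f(z)=z_1^{a_1}+\cdots+z_r^{a_r}$. We let $B$ be a contractible smooth affine variety and $x\in\cO(B)$ be a function whose zero scheme $Z$ is smooth and non-empty, possibly disconnected. A matrix $G\in\mathrm{Mat}_{r,r}(\cO(B))$ is called admissible if its restriction $g=G|_Z$ belongs to $\GL_r(\cO(Z))$. For such a matrix and an integer $e\geq1$, we put
$$P_e(G)=x^{e+1}y+x^e+f(zG)\in\cO(B)[y,z_1,\ldots,z_r],$$
and we let $X(G)\subset B\times\A^{1+r}$ be the hypersurface with equation $P_1(G)=0$.
\end{nota}

The hypersurface $X(G)$ is isomorphic to $(B\setminus Z)\times\A^r$ over $B\setminus Z$. At a point over $Z$, some derivative $\partial P_1(G)/\partial z_i$ is nonzero unless $z=0$, in which case $dP_1(G)=dx\neq0$. Since the part of $X(G)$ lying over $Z$ has codimension one, $X(G)$ is a smooth irreducible variety of dimension $\dim B+r$. Its projection to $B$ is surjective.

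\subsection{Stable and analytic isomorphism types}

The twist by $G$ can be undone with $r$ extra variables, and often holomorphically with none. We denote the identity matrix by $I$.

\begin{prop}\label{stable}
For every admissible matrix $G$ and every $e\geq1$, the following hold:
\begin{itemize}
\item[a)] There is a $B$-automorphism of $B\times\A^{1+r}\times\A^r$ which pulls $P_e(I)$ back to $P_e(G)$. In particular, $X(G)\times\A^r\cong X(I)\times\A^r$.
\item[b)] If $g:Z\to\GL_r(\C)$ is null-homotopic, then there is a holomorphic automorphism of $B\times\A^{1+r}$ which pulls $P_e(I)$ back to $P_e(G)$.
\end{itemize}
\end{prop}

\begin{proof}
Being invertible modulo $x$, the matrix $G$ has an inverse $G^*\in\mathrm{Mat}_{r,r}(\cO(B))$ modulo $x^{e+1}$. As in Whitehead's lemma, the matrix
$$W=\begin{pmatrix}I&G\\0&I\end{pmatrix}\begin{pmatrix}I&0\\-G^*&I\end{pmatrix}\begin{pmatrix}I&G\\0&I\end{pmatrix}\begin{pmatrix}0&-I\\I&0\end{pmatrix}\in\GL_{2r}(\cO(B))$$
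is congruent to $\mathrm{diag}(G,G^*)$ modulo $x^{e+1}$. Let $w=(w_1,\ldots,w_r)$ be new variables and put $(z',w')=(z,w)W$. Then $f(z')=f(zG)+x^{e+1}h$ for some $h\in\cO(B)[z,w]$, and the automorphism $(y,z,w)\mapsto(y-h,z',w')$ proves a).

For b), note that $G$ takes values in $\GL_r(\C)$ on a closed tubular neighborhood of $Z$ and is null-homotopic there. It thus extends from this neighborhood to a continuous map $B\to\GL_r(\C)$. By the Oka principle with jet interpolation \cite[Theorem 5.4.4]{Fo}, a continuous map from a Stein manifold to a complex Lie group which is holomorphic near a closed submanifold agrees along it, to any given order, with a global holomorphic map. So there is a holomorphic map $\tilde G:B\to\GL_r(\C)$ congruent to $G$ modulo $x^{e+1}$. Writing $f(z\tilde G)=f(zG)+x^{e+1}h$ with $h$ holomorphic, we take the automorphism $(y,z)\mapsto(y-h,z\tilde G)$.
\end{proof}

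\subsection{Contractibility}

The next proposition is a variant of the results of Kaliman and Zaidenberg \cite[\S 3]{KZ} on the topology of affine modifications. We give a direct argument.

\begin{prop}\label{contractible}
For every admissible matrix $G$, the variety $X(G)$ is contractible.
\end{prop}

\begin{proof}
By Proposition \ref{stable} a), we only have to consider $X=X(I)$. This is the fiber product of $x:B\to\C$ with the first projection of
$$R=\{(x,y,z)\in\C^{2+r} \mid x^2y+x+f(z)=0\}.$$
We write $X^*$, $B^*$ and $R^*$ for the open subsets where $x\neq0$. Homology is taken with integer coefficients.

We first claim that $H_*(R,R^*)\to H_*(\C,\C^*)$ is an isomorphism. On $R$, we have $(1+2xy)^2=1-4yf(z)$. So the open neighborhood $\{\mathrm{Re}(1+2xy)>0\}$ of $\{x=0\}$ in $R$ is the graph of the function
$$x=\frac{-2f(z)}{1+\sqrt{1-4yf(z)}}\quad\textrm{on}\quad\{(y,z)\mid yf(z)\notin[\tfrac14,\infty)\}.$$
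Scaling $y$ to $0$ retracts this set onto $\C^r$ and preserves the locus $\{x\neq 0\}=\{f\neq0\}$. By excision, the claim thus reduces to the assertion that $f:\{f\neq0\}\to\C^*$ induces an isomorphism in homology. This map is a locally trivial fibration. By the theorem of Pham and Brieskorn \cite[Theorem 9.1]{Mi}, the reduced homology of its fiber is free and concentrated in degree $r-1$, and the eigenvalues of the monodromy are the products $\omega_1\cdots\omega_r$ with $\omega_i^{a_i}=1$ and $\omega_i\neq1$. As $r\geq2$ and the $a_i$ are pairwise coprime, the order of such a product has at least two prime factors. The characteristic polynomial of the monodromy therefore takes the value $1$ at $1$, and the claim follows from the Wang sequence.

Since $x$ is a submersion along $Z$, some neighborhood of $Z$ in $B$ is diffeomorphic to a neighborhood of $Z\times\{0\}$ in $Z\times\C$ by a map with second component $x$. Excision identifies $H_*(X,X^*)\to H_*(B,B^*)$ with
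$$H_*(Z\times R,Z\times R^*)\to H_*(Z\times\C,Z\times\C^*),$$
which is an isomorphism by the claim and the K\"unneth formula. Since $X^*\cong B^*\times\A^r$, the five lemma shows that $X\to B$ is a homology isomorphism. So $X$ is acyclic.

Finally, $\pi_1(X)$ is a quotient of $\pi_1(X^*)=\pi_1(B^*)$. As $B$ is simply connected, the latter group is normally generated by the boundaries of small discs transversal to the components of $Z$. These discs lift to $X$, because $X\to B$ is a submersion at the points with $x=0$ and $z\neq0$. Thus $X$ is also simply connected, hence contractible.
\end{proof}

\section{Isomorphism types of $\A^m$-cylinders for $m\leq r-2$}

\subsection{A Chern class of invertible matrices}

We use the Deligne--Beilinson cohomology of smooth, possibly disconnected, varieties $U$, for which we refer to \cite[\S\S 2, 3 and 7]{EV}. It is contravariant, has cup products and cycle classes, satisfies $H^1_{\mathcal D}(U,\Z(1))=\cO(U)^*$, and fits into natural exact sequences
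\begin{equation}\label{DB}
0\to\frac{H^{i-1}(U,\C)}{F^j+H^{i-1}(U,\Z(j))}\to H^i_{\mathcal D}(U,\Z(j))\to H^i(U,\Z(j))\to H^i(U,\C)/F^j,
\end{equation}
where $F^\bullet$ is the Hodge filtration. We put $\bH(U)=H^{2r-1}_{\mathcal D}(U,\Z(r))$. Since $r\geq2$, this group is zero when $U$ is contractible. The following proposition records the properties of Beilinson's Chern class that we need.

\begin{prop}\label{chern}
For smooth affine $U$, there is a natural homomorphism $c:K_1(\cO(U))\to\bH(U)$ which vanishes on $\GL_N(\cO(U))$ for $N<r$. For $g\in\GL_r(\cO(U))$, the image of $c(g)$ in $H^{2r-1}(U,\Z(r))$ is the pull-back of a generator by the first row $U\to\C^r\setminus\{0\}$ of $g$.
\end{prop}

\begin{proof}
The ring $H^*(\GL_N,\Z)$ is an exterior algebra on primitive classes $\epsilon_j$ of degree $2j-1$ and Hodge type $(j,j)$, where $1\leq j\leq N$ \cite[\S 9.1]{De}. With the convention $\epsilon_j=0$ for $j>N$, these classes are compatible with the inclusions $\GL_N\subset\GL_{N+1}$, and $\epsilon_N$ is the pull-back of a generator by the first row.

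A product of $s$ such classes of total degree $2r-2$ has $s\geq2$ and Hodge type $(r-1+s/2,r-1+s/2)$, so it lies in $F^r$. By \eqref{DB}, the map $\bH(U)\to H^{2r-1}(U,\Z(r))$ is therefore injective for $U=\GL_N$ and for $U=\GL_N\times\GL_N$. It follows that $(2\pi i)^r\epsilon_r$ has a unique lift $\hat\epsilon\in\bH(\GL_N)$, and that this lift is primitive, compatible with the inclusions, and zero for $N<r$. Hence $g\mapsto g^*\hat\epsilon$ is a homomorphism from $\GL(\cO(U))$ to the abelian group $\bH(U)$, and it factors through $K_1(\cO(U))$.
\end{proof}

In particular, $c$ is defined on automorphisms of vector bundles over $U$, and it is additive with respect to invariant subbundles. It vanishes on triangular matrices.

We now produce matrices whose class varies continuously. Let $Q\subset\A^{2r-1}$ be the smooth quadric with equation $\sum_{i=1}^{r-1}u_iv_i=s(1-s)$.

\begin{prop}\label{matrices}
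There exists a matrix $\Gamma=(\Gamma_\lambda)_{\lambda\in\Gm}\in\GL_r(\cO(Q\times\Gm))$ with $\Gamma_1=I$ and the following property. Let $U$ be smooth and equidimensional, and let $\nu:U\to Q$ be the composition of a finite surjective morphism $U\to Q\times\A^l$ with the projection. Then $\lambda\mapsto c(\nu^*\Gamma_\lambda)$ is a group homomorphism $\C^*\to\bH(U)$ with finite kernel.
\end{prop}

\begin{proof}
The row $\rho=(1+(\lambda-1)s,u_1,\ldots,u_{r-1})$ is unimodular on $Q\times\Gm$, since $s\in\{0,1\}$ where all the $u_i$ vanish. By a theorem of Suslin \cite{Su}, for every unimodular row $(b_0,\ldots,b_{r-1})$ over a commutative ring, $(b_0,b_1,b_2^2,\ldots,b_{r-1}^{r-1})$ is the first row of an invertible matrix. Let $\Delta$ be such a matrix for $\rho$ and put $\Gamma_\lambda=\Delta_\lambda\Delta_1^{-1}$.

The variety $Q\times\Gm$ deformation retracts onto the product $S^{2r-2}\times S^1$ defined by $v_i=\bar u_i$, $s\in[0,1]$ and $|\lambda|=1$. Under the map $\rho/|\rho|:S^{2r-2}\times S^1\to S^{2r-1}$, the point $(-1,0,\ldots,0)$ has the single preimage $u=0$, $s=1$, $\lambda=-1$. Near it, we have $\rho=(\lambda+O(|u|^2),u)$, so the map is a local diffeomorphism there and has degree $\pm1$. The first row of $\Delta$ thus has degree $\pm(r-1)!$.

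Let $\theta\in H^{2r-2}_{\mathcal D}(Q,\Z(r-1))$ be the class of the subvariety $\{u=0,\,s=0\}$. This subvariety meets $S^{2r-2}$ transversally in one point, so the image $\bar\theta$ of $\theta$ generates $H^{2r-2}(Q,\Z(r-1))$. In particular, $F^rH^{2r-2}(Q,\C)=0$. View the coordinate $\lambda$ as an element of $H^1_{\mathcal D}(\Gm,\Z(1))$. By Proposition \ref{chern}, for a suitable $\delta=\pm(r-1)!$, the class $c(\Delta)-\delta\,\theta\cup\lambda$ vanishes in singular cohomology. By \eqref{DB}, it comes from $H^{2r-2}(Q\times\Gm,\C)=H^{2r-2}(Q,\C)$, hence is pulled back from $Q$. Restricting to the fibers over $\lambda$ and $1$, we get
$$c(\Gamma_\lambda)=\delta\,\theta\cup\lambda\quad\textrm{for every }\lambda\in\C^*.$$
Up to sign, this is the class of $\delta\log(\lambda)\,\bar\theta$ in the left-hand term of \eqref{DB}.

So $\lambda\mapsto c(\nu^*\Gamma_\lambda)$ is a homomorphism. If $\lambda$ lies in its kernel, then $\delta\log(\lambda)\,\nu^*\bar\theta$ belongs to $F^r+H^{2r-2}(U,\Z(r))$. The Gysin map of $U\to Q\times\A^l$ is a morphism of integral mixed Hodge structures, and it sends $\nu^*\bar\theta$ to $d\,\bar\theta$, where $d\geq1$ is the degree. Applying it, we obtain $d\delta\log(\lambda)\in2\pi i\Z$, that is, $\lambda^{d\delta}=1$.
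\end{proof}

\subsection{The obstruction}

The exponents of $f$ were chosen distinct in order to control the differential of an isomorphism in the directions normal to a singular locus.

\begin{lem}\label{flag}
Let $2\leq b_1<\cdots<b_t$ be integers. Consider two germs of complex manifolds, with coordinates $(\xi_1,\ldots,\xi_t,\eta)$ and $(\xi'_1,\ldots,\xi'_t,\eta')$, where $\eta$ and $\eta'$ are tuples. Let $h=\sum\alpha_i\xi_i^{b_i}$ and $h'=\sum\alpha_i'(\xi_i')^{b_i}$, where the $\alpha_i$ and $\alpha'_i$ are units. Then every isomorphism $\Phi$ between the germs such that $\Phi^*h'=h$ maps $\{\xi=0\}$ onto $\{\xi'=0\}$, and along $\{\xi=0\}$, the form $\Phi^*d\xi_i'$ is a linear combination of $d\xi_1,\ldots,d\xi_i$.
\end{lem}

\begin{proof}
By Nakayama's lemma, $h$ and its partial derivatives generate the ideal $\mathfrak{j}=(\xi_1^{b_1-1},\ldots,\xi_t^{b_t-1})$, and similarly for $h'$. These two ideals correspond to each other under $\Phi$. This gives the first assertion and shows that $(\Phi^*\xi_i')^{b_i-1}\in\mathfrak{j}$. Restrict this relation to the $\xi_j$-axis through a point of $\{\xi=0\}$. If $j>i$, then $b_j>b_i$, so $\Phi^*\xi_i'$ vanishes on this axis to order at least two.
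\end{proof}

For $m\geq0$, let $A=B\times\A^{1+r+m}$, with coordinates $y$, $z$ and $w_1,\ldots,w_m$ on the second factor. Let
$$\Sigma=\{x=0,\,z=0\}\cong Z\times\A^{1+m}\subset A$$
and let $p:\Sigma\to Z$ be the projection. The following proposition is the main step in the proof of the theorem.

\begin{prop}\label{obstruction}
Let $G$ and $G'$ be admissible matrices with restrictions $g$ and $g'$ to $Z$, and let $m\leq r-2$. Then $c(g)=c(g')$ in $\bH(Z)$ in each of the following cases:
\begin{itemize}
\item[a)] There is a $B$-isomorphism $\Phi:X(G)\times\A^m\to X(G')\times\A^m$.
\item[b)] The variety $B$ is an affine space, $e>a_r$, and there is an automorphism $\Phi$ of $A$ such that $\Phi^*P_e(G')=P_e(G)$, $\Phi(\Sigma)=\Sigma$ and $p\circ\Phi|_\Sigma=p$.
\end{itemize}
\end{prop}

\begin{proof}
Put $V=\Omega_A$, and let $M$ and $M'$ be the source and the target of $\Phi$. In case a), $\Sigma$ is the singular locus of the divisor $\{x=0\}$ both in $M$ and in $M'$. So in both cases, $\Phi$ restricts to a $Z$-automorphism of $\Sigma$.

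We first associate to $\Phi$ an automorphism $J$ of the vector bundle $V|_M$. In case b), $V$ is trivialized by the differentials of the coordinates, and $J$ is the Jacobian matrix of $\Phi$. In case a), $V$ is pulled back from $B$, which gives an identification $\Phi^*(V|_{M'})=V|_M$. The conormal sequence
$$0\to\cO_M\cdot dP_1(G)\to V|_M\to\Omega_M\to0$$
splits since $M$ is affine, and so does the one for $M'$. Hence the differential $\Phi^*\Omega_{M'}\to\Omega_M$ lifts to an automorphism $J$ of $V|_M$ which sends the pull-back of the section $dP_1(G')$ to $dP_1(G)$. In both cases $M$ is contractible, by Proposition \ref{contractible} in case a). Thus $c(J)=0$, and so
\begin{equation}\label{vanish}
c(J|_\Sigma)=0.
\end{equation}

We now compute this class in another way. Let $N\subset V|_\Sigma$ be the conormal bundle of $\Sigma$ in $A$, which is free with basis $dx,dz_1,\ldots,dz_r$. In both cases, the identification of $\Phi^*V$ with $V$ along $\Sigma$ is the one which comes from the facts that $V|_\Sigma$ is pulled back from $Z$ and that $p\circ\Phi|_\Sigma=p$. Therefore $J|_\Sigma$ preserves $N$ and induces the differential of $\Phi|_\Sigma$ on $V|_\Sigma/N=\Omega_\Sigma$. In the exact sequence
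$$0\to p^*\Omega_Z\to\Omega_\Sigma\to\Omega_{\Sigma/Z}\to0,$$
this differential is the identity on $p^*\Omega_Z$. The bundle $\Omega_{\Sigma/Z}$ is free of rank $m+1<r$, so $c$ vanishes on all its automorphisms by Proposition \ref{chern}. By additivity, \eqref{vanish} reduces to $c(J|_N)=0$.

Put $\zeta=zG$ and $\zeta'=zG'$. Let $\gamma$ be the automorphism of $N$ which fixes $dx$ and maps $dz_i$ to $d\zeta_i$. Its matrix is $\mathrm{diag}(1,p^*g)$. Define $\gamma'$ in the same way from $\zeta'$. We claim that $\gamma^{-1}\circ J|_N\circ\gamma'$ is triangular for a suitable ordering of the basis.

In case a), we have $dP_1(G)=dP_1(G')=dx$ along $\Sigma$, so $J$ fixes $dx$. Near a point of $\Sigma$, the functions $\zeta_i$ are part of a system of local coordinates on $M$ and define $\Sigma$, and we have $x=-(1+xy)^{-1}\sum\zeta_i^{a_i}$. The same holds on $M'$ with $\zeta'$. Lemma \ref{flag}, applied to the function $x$, gives the claim for the ordering $dx,dz_1,\ldots,dz_r$. In case b), the functions $\zeta_1,\ldots,\zeta_r,x$ are part of a system of local coordinates on $A$, and we have $P_e(G)=\sum\zeta_i^{a_i}+(1+xy)x^e$ with $e>a_r$. The lemma then gives the claim for the ordering $dz_1,\ldots,dz_r,dx$.

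Since $c$ vanishes on triangular matrices, we conclude that
$$p^*(c(g)-c(g'))=c(\gamma)-c(\gamma')=c(J|_N)=0.$$
As $p$ has a section, $c(g)=c(g')$.
\end{proof}

To reduce arbitrary isomorphisms to those above, we use two classical properties of the logarithmic Kodaira dimension \cite[Chapter 11]{Ii}. First, a smooth variety of log-general type has a finite automorphism group. Second, a smooth variety which admits a dominant morphism to a smooth variety of log-general type of the same dimension is itself of log-general type, hence is not an $\A^1$-cylinder. The next lemma is the argument of Iitaka and Fujita \cite{IF}.

\begin{lem}\label{descent}
Let $U$ and $Y$ be smooth irreducible varieties of the same dimension, with $Y$ of log-general type. Then every dominant morphism $\psi:U\times\A^l\to Y$ factors through $U$.
\end{lem}

\begin{proof}
Otherwise, after permuting the coordinates, we can write $U\times\A^l=U_1\times\A^1$ in such a way that at a general point $(u,t)$, the differential $d\psi$ is surjective and $d\psi(\partial_t)\neq0$. Choose a smooth locally closed subvariety $U_2\subset U_1$ of dimension $\dim Y-1$ through $u$ whose tangent space is mapped by $d\psi$ onto a complement of the line spanned by $d\psi(\partial_t)$. Then $U_2\times\A^1\to Y$ is dominant, a contradiction.
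\end{proof}

\subsection{The families}

It remains to choose $B$, $x$ and $G$. Let $r=n+2$ and $T=\Gm^k$. Suppose given a contractible smooth affine variety $B$ with a finite surjective morphism $\pi:B\to\A^{2r-1}\times\A^l$. Let $q\in\cO(B)$ be the pull-back of the sum of the squares of the coordinates of $\A^{2r-1}$. Choose distinct nonzero regular values $\beta_1,\ldots,\beta_k$ of $q$ and put
$$x=\prod_{i=1}^k(q-\beta_i).$$
Then $Z$ is the disjoint union of the smooth hypersurfaces $Z_i=\{q=\beta_i\}$. A nonzero level set of the sum of squares is isomorphic to $Q$, so $\pi$ induces finite surjective morphisms $Z_i\to Q\times\A^l$. Let $\nu_i:Z_i\to Q$ be their first components.

Define $g\in\GL_r(\cO(Z\times T))$ by $g_\lambda|_{Z_i}=\nu_i^*\Gamma_{\lambda_i}$, and lift it to a matrix $G\in\mathrm{Mat}_{r,r}(\cO(B\times T))$. Each $G_\lambda$ is admissible. Each $g_\lambda$ is null-homotopic, because $T$ is connected and $g_{(1,\ldots,1)}=I$. Finally, by Proposition \ref{matrices},
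\begin{equation}\label{finite}
\textrm{the map } T\to\bH(Z),\ \lambda\mapsto c(g_\lambda),\textrm{ has finite fibers.}
\end{equation}
The two parts of the theorem correspond to two choices of $B$.

\begin{ex}
Let $S$ be the Ramanujam surface \cite{Ram}, a contractible smooth affine surface of log-general type. Let $B=S^r$, which is again contractible and of log-general type, and let $\pi:B\to\A^{2r-1}\times\A^1$ be a Noether normalization. The equation $x^2y+x+f(zG)=0$ defines a smooth affine morphism $\mathcal{X}\to T$ with fibers $X_\lambda=X(G_\lambda)$ of dimension $3r=3n+6$. By Propositions \ref{stable} and \ref{contractible}, these fibers are contractible and biholomorphic to each other, and their $\A^{n+2}$-cylinders are all isomorphic.

We claim that every isomorphism $\Phi:X_\mu\times\A^n\to X_\lambda\times\A^n$ lies over an automorphism of $B$. Apply Lemma \ref{descent} to the composition of $\Phi$ with the projection to $B$, restricted to the open subset $(B\setminus Z)\times\A^{r+n}$. It shows that $\Phi^*\cO(B)\subset\cO(B)[x^{-1}]$. Suppose that $h/x^j$ is regular on $X_\mu\times\A^n$, where $h\in\cO(B)$ and $j\geq1$. Then $h$ vanishes on $Z$ because $X_\mu\to B$ is surjective, so $x$ divides $h$. By induction on $j$, we get $\Phi^*\cO(B)\subset\cO(B)$. The same holds for $\Phi^{-1}$, which proves the claim.

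Now fix $\lambda$. For each $\mu$ for which it is possible, choose an isomorphism $\Phi_\mu:X_\mu\times\A^n\to X_\lambda\times\A^n$. If $\Phi_\mu$ and $\Phi_{\mu'}$ lie over the same automorphism of $B$, then $\Phi_{\mu'}^{-1}\circ\Phi_\mu$ is a $B$-isomorphism, and so $c(g_\mu)=c(g_{\mu'})$ by Proposition \ref{obstruction} a). Since $\mathrm{Aut}(B)$ is finite, \eqref{finite} shows that only finitely many $\mu$ occur. This proves the first part of the theorem.
\end{ex}

\begin{ex}
Let $B=\A^{2r-1}$ and $l=0$, and let $\pi$ raise every coordinate to the power $r$. Each $Z_i$ is then the complement of a smooth hyperplane section in a Fermat hypersurface of degree $2r$ in $\mathbb{P}^{2r-1}$. This projective hypersurface has trivial canonical bundle, so $Z_i$ is of log-general type. In particular, $\mathrm{Aut}(Z)$ is finite.

Put $e=a_r+1$ and $P_\lambda=P_e(G_\lambda)$, and let $H_\lambda=\{P_\lambda=1\}\subset\A^{3r}$. The critical locus of $P_\lambda$ is $\{x=0,\,z=0\}$, on which $P_\lambda$ vanishes, so $H_\lambda$ is smooth. It is irreducible because $P_\lambda-1$ has degree one in $y$ with coprime coefficients. By Proposition \ref{stable}, the $H_\lambda$ are all equivalent under holomorphic automorphisms, and their $\A^{n+2}$-cylinders are all equivalent.

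Let $\Phi$ be an automorphism of $A=\A^{3r+n}$ which maps $H_\mu\times\A^n$ onto $H_\lambda\times\A^n$. Then $\Phi^*(P_\lambda-1)=\kappa(P_\mu-1)$ for some $\kappa\in\C^*$. So $\Phi$ preserves the common critical locus $\Sigma$ of $P_\lambda$ and $P_\mu$, and evaluating on $\Sigma$ gives $\kappa=1$. By Lemma \ref{descent}, applied to the components of $\Sigma=Z\times\A^{1+n}$, the restriction $\Phi|_\Sigma$ lies over an automorphism of $Z$. If two such equivalences, for parameters $\mu$ and $\mu'$, induce the same automorphism of $Z$, then Proposition \ref{obstruction} b), applied to the composition of one with the inverse of the other, gives $c(g_\mu)=c(g_{\mu'})$. By \eqref{finite} and the finiteness of $\mathrm{Aut}(Z)$, only finitely many $\mu$ occur for a given $\lambda$. This proves the second part of the theorem.
\end{ex}

\end{document}
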